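\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fil}{Fil}

\title{Special Points of Bounded Height on Arbitrary Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

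\begin{document}

\begin{abstract}
Let $S$ be a Shimura variety, not necessarily of abelian type. We prove that $S$ has only finitely many special points of bounded Weil height, with no restriction on their degrees. The main step is quantitative: on each component of positive dimension, the special points of height at most $B$ lie on a single hypersurface whose degree is at most exponential in $B$. The proof is unconditional and uses no formula for the height. It applies in particular to the exceptional types $E_6$ and $E_7$.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns lower bounds for heights of special points. In a torus or an abelian variety, the torsion points are Zariski dense and have bounded height. Special points of Shimura varieties resemble torsion points in many ways, but their heights are expected to tend to infinity. For the modular curve this follows from the Chowla--Selberg formula. For the moduli space of abelian varieties, Mocz \cite{Moc17} deduced it from the conjectures of Colmez and Artin. Both arguments compute the Faltings height of a CM abelian variety, and so they do not reach Shimura varieties which are not of abelian type. We prove the statement for all Shimura varieties.

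\subsection{Statement of Main Theorem}

We regard a Shimura variety as a quasi-projective variety over $\Qb$ through its canonical model. Fix a locally closed embedding into a projective space, and let $h$ be the restriction of the absolute logarithmic Weil height. Whether a set has bounded height does not depend on the embedding.

\begin{thm}\label{thm:finite}
Let $S$ be any Shimura variety and let $B$ be a real number. There are only finitely many special points $x\in S(\Qb)$ with $h(x)\le B$.
\end{thm}

We deduce this from a quantitative statement. A \emph{hypersurface section of degree $d$} of an irreducible variety $S\subset\PP^M$ is the intersection of $S$ with a hypersurface of degree $d$ which does not contain $S$.

\begin{thm}\label{thm:hypersurface}
Let $S\subset\PP^M$ be a geometric component, of positive dimension, of any Shimura variety. There is a constant $c>0$ such that, for every $B\ge1$, the special points $x\in S(\Qb)$ with $h(x)\le B$ all lie in one hypersurface section of degree at most $e^{cB}$.
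\end{thm}

The exponential cannot be improved in general. On the modular curve, the singular moduli $j(f\sqrt{-1})$ for $f\ge2$ are distinct and have height $O(\log f)$.

The proof of Theorem \ref{thm:hypersurface} uses neither the Andr\'e--Oort conjecture nor lower bounds for Galois orbits. The passage to Theorem \ref{thm:finite} uses the Andr\'e--Oort conjecture, now a theorem \cite{PST21}. That step is qualitative, and we do not obtain a lower bound for the height of an individual special point in terms of its discriminant.

\subsection{Motivation}

Upper bounds for heights of special points have been studied closely because of their role in the Andr\'e--Oort conjecture. Tsimerman \cite{Tsi18} bounded the height subpolynomially in the discriminant on $\mc A_g$. Binyamini, Schmidt and Yafaev \cite{BSY23} showed that such a bound implies the conjecture in general. Pila, Shankar and Tsimerman \cite{PST21} proved it for every Shimura variety.

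The published lower bounds have a narrower scope.
\begin{enumerate}
\item The height of a singular modulus grows at least like the logarithm of its discriminant; see \cite{Col98,Hab15}.
\item Colmez \cite{Col98} bounded from below the Faltings height of an abelian variety with complex multiplication by a maximal order, assuming his conjectural height formula and Artin's holomorphy conjecture. For the case of abelian surfaces and an application, see \cite{HP17}.
\item Mocz \cite{Moc17} controlled the variation of the height in a CM isogeny class. Under the same two conjectures, she proved that there are finitely many CM abelian varieties of given dimension and bounded Faltings height.
\end{enumerate}

In \cite{PST21} the height of a special point on a general Shimura variety is compared with a linear combination of Faltings heights. The coefficients have both signs, and the error is only required to be subpolynomial in the discriminant. This suffices for an upper bound. It cannot give a lower bound, since the height itself is expected to be logarithmic in the discriminant. So even an optimal lower bound on $\mc A_g$ would not transfer to other types in this way, and we work on the Shimura variety directly.

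\subsection{Idea of the Proof}

Let $x$ be a special point and $p$ a large prime. The reciprocity law maps the local Galois groups above $p$ to $G(\Q_p)$. Either their images lie in the level subgroup or they do not, and each case forces some height.

In the first case $x$ has bounded ramification above $p$, and its reduction is not ordinary. It therefore lies modulo $p$ on the zero locus of a Hasse invariant, which has degree $O(p)$. If this happens for all $p$ in a set $P$, an auxiliary polynomial which is highly divisible along these loci gives
\[h(x)+1\gg\sum_{p\in P}\frac{\log p}{p},\]
unless it vanishes at $x$. Congruences at many primes are combined in a similar way by Bombieri and Zannier \cite{BZ01} and in Salberger's global determinant method \cite{Sal23}. Outside abelian type, the Hasse invariant comes from the crystallinity theorem of Esnault and Groechenig.

In the second case a Galois conjugate $x'$ of $x$ is a Hecke translate of $x$ of degree $p^{O(1)}$. This relation between Galois and Hecke orbits is the one exploited by Edixhoven and Yafaev \cite{EY03}. We show that points of such a Hecke correspondence have height $\gg\log p$ outside a divisor of degree $p^{O(1)}$. Since $h(x')=h(x)$, this bounds $h(x)$ from below. For the modular curve, the height of a Hecke correspondence was computed by Cohen \cite{Coh84} and Autissier \cite{Aut03}. We have no such formula. Instead we apply the first case to the fibre of the correspondence over one well-chosen special point. We then pass from this fibre to the whole correspondence by an elementary form of the inequality of Zhang \cite{Zha95} and David--Philippon \cite{DP99} between the height of a variety and the heights of its points.

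\subsection{Structure of the Article}

Section \ref{sec:special} recalls facts about heights and establishes the dichotomy at a prime. Section \ref{sec:hasse} constructs the Hasse hypersurfaces. Sections \ref{sec:auxiliary} and \ref{sec:hecke} treat the two cases, and Section \ref{sec:proof} proves the main theorems.

\section{Heights and Special Points}\label{sec:special}

\subsection{Heights}

The height of a nonzero polynomial is the projective height of its vector of coefficients. We use three standard facts.
\begin{enumerate}
\item[(H1)] If $\phi$ is a morphism of embedded quasi-projective varieties over $\Qb$, then $h(\phi(x))\ll h(x)+1$. If $\phi$ is finite, then also $h(x)\ll h(\phi(x))+1$.
\item[(H2)] If $F=F_1\cdots F_s$, then $|h(F)-\sum_i h(F_i)|$ is at most the sum of the partial degrees of $F$. This is Gelfond's inequality \cite[\S1.6]{BG06}.
\item[(H3)] If a nonzero subspace $W\subset\Qb^D$ is cut out by linear forms of height at most $H$, then it contains a nonzero vector of height at most
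\[\frac{D}{\dim W}(H+\log D)+\log D+1.\]
This is the absolute Siegel lemma; see \cite[Thm.~5.2]{Zha95} and \cite[Lem.~4.7]{DP99}.
\end{enumerate}

We also recall that an equidimensional closed subset of degree $d$ in projective space is an intersection of hypersurfaces of degree at most $d$. If it is defined over a perfect field, these can be taken over that field. In particular, a divisor of degree $d$ on an irreducible projective variety lies in a hypersurface section of degree at most $d$.

\subsection{Notation}\label{subsec:notation}

We refer to \cite{Del79,Mil05} for Shimura varieties. Until Section \ref{sec:proof}, $(G,X)$ is a Shimura datum with $G$ adjoint and $\Q$-simple, and $n\coloneqq\dim X\ge1$. Let $X^+$ be a component of $X$ and let $G(\Q)^+$ be its stabilizer in $G(\Q)$. Let $K\subset G(\A_f)$ be a neat compact open subgroup, which we may take as small as we like. Put
\[\Gamma\coloneqq G(\Q)^+\cap K,\qquad S\coloneqq\Gamma\backslash X^+.\]
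We write $[z]\in S$ for the class of $z\in X^+$.

Embed the Baily--Borel compactification $S^*$ in $\PP^M$ by a basis $X_0,\dots,X_M$ of the pluricanonical automorphic forms of some large weight. We choose the basis so that $X_0,\dots,X_n$ have no common zero on $S^*$. Let $k$ be a Galois number field which contains the reflex field and over which $S$ and the embedding are defined. It will be enlarged once, in Proposition \ref{prop:hasse}.

Let $V\coloneqq\Lie G$ and $m\coloneqq\dim V$, and fix a lattice $\Lambda\subset V$. Let $\|\cdot\|_p$ be the operator norm on $\End(V\otimes\Qb_p)$ defined by $\Lambda$. All constants, and the meaning of ``large prime'', depend only on the data that we fix. For large $p$ we have $K=K^pK_p$, where
\[K_p=\{g\in G(\Q_p):\|g\|_p\le1\}\]
is hyperspecial.

\subsection{Reciprocity}

Let $x=[z]$ be special, so that $z$ factors through $T_\R$ for a maximal $\Q$-torus $T\subset G$. Let $\mu_z$ be the associated cocharacter of $T$. Its weights on $V$ are $-1,0,1$, and each of $\pm1$ has multiplicity $n$. Let $E_z$ be the compositum of $k$ and the field of definition of $\mu_z$. The conjugates of $\mu_z$ over $k$ lie in one Weyl orbit, so $[E_z:\Q]\le d_0$ for a constant $d_0$.

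Taking the norm of $\mu_z$ gives a homomorphism $r_z\colon\Res_{E_z/\Q}\mathbb G_m\to T$. By the definition of the canonical model, $E_z(x)/E_z$ is abelian, and the suitably normalized Artin symbol of a finite id\`ele $s$ sends $x=[z,1]$ to $[z,r_z(s)]$.

\begin{defn}
Let $p$ be a large prime. The special point $x=[z]$ is \emph{bounded at $p$} if $r_z\big((E_z\otimes\Q_p)^\times\big)\subset K_p$.
\end{defn}

This does not depend on the choice of $z$ or $T$.

\begin{lem}\label{lem:bounded}
Suppose that $x=[z]$ is bounded at $p$.
\begin{enumerate}
\item The ramification indices of $k(x)/\Q$ above $p$ are at most $d_0$.
\item If $p$ splits completely in $k$, there is no embedding $\Qb\to\Qb_p$ under which $\mu_z$ is defined over $\Q_p$.
\end{enumerate}
\end{lem}
\begin{proof}
By reciprocity, the decomposition groups of $E_z(x)/E_z$ above $p$ are trivial. This gives (1). An embedding as in (2) would induce a place $w$ with $E_{z,w}=\Q_p$. On $E_{z,w}^\times$ the map $r_z$ would then be the nontrivial cocharacter $\mu_z$, whose image is unbounded.
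\end{proof}

When $x$ is not bounded at $p$, we need an element of the image which leaves $K_p$ by a controlled amount. No assumption is made on the position of $T$ relative to $\Lambda$.

\begin{lem}\label{lem:displacement}
There is a positive integer $c_1$ with the following property. If $p$ is large and $x=[z]$ is not bounded at $p$, then $r_z\big((E_z\otimes\Q_p)^\times\big)$ contains an element $t$ with $1<\|t\|_p\le p^{c_1}$.
\end{lem}
\begin{proof}
Assume $p>\max(2m,d_0)$. Choose a completion $L$ of $E_z$ above $p$ with $r_z(L^\times)\not\subset K_p$, and put $d=[L:\Q_p]$. Let $\rho\colon L\to\End(V\otimes\Q_p)$ be the differential of $r_z$. We have $V\otimes\Qb_p=\bigoplus_\nu V_\nu$, indexed by distinct tuples $\nu=(\nu_\tau)$ with entries in $\{-1,0,1\}$, where $\tau$ runs over the embeddings of $L$. On $V_\nu$ the element $r_z(u)$ acts by $\prod_\tau\tau(u)^{\nu_\tau}$, and $\rho(a)$ acts by $\nu(a)\coloneqq\sum_\tau\nu_\tau\tau(a)$.

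Suppose first that $\|\rho(a)\|_p\ge p^2$ for some $a\in\mc O_L$. Multiplying by a power of $p$, we find $b\in p\mc O_L$ such that $A\coloneqq\rho(b)$ has norm $p$. Put $t\coloneqq r_z(\exp b)=\exp A$. The eigenvalues of $A/p$ are integral, so the Cayley--Hamilton theorem gives
\[A^i\in\sum_{j<m}p^{i-j}\Z_pA^j\qquad(i\ge m).\]
Since $p>2m$, we have $v_p(i!)\le i-m+1$ for $i\ge m$. Hence $t\in\sum_{j<m}\Z_pA^j$, and $\|t\|_p\le p^{m-1}$. The eigenvalues of $(t-1)/p$ are also integral. The same argument applied to the logarithm gives $A\in\Z_p[t]$. Therefore $\|t\|_p>1$.

Now suppose that $\|\rho(a)\|_p\le p$ for all $a\in\mc O_L$. Let $e_1,\dots,e_d$ be a $\Z_p$-basis of $\mc O_L$. As $L/\Q_p$ is tame, the inverse of the matrix $(\tau(e_i))$ has entries of absolute value at most $p^d$. If $\nu\ne\nu'$, some entry of $\nu-\nu'$ is a $p$-adic unit. So there is an index $i$ with $|\nu(e_i)-\nu'(e_i)|_p\ge p^{-d}$. The projector onto $V_\nu$ is the product, over $\nu'\neq\nu$, of the corresponding operators
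\[\frac{\rho(e_i)-\nu'(e_i)}{\nu(e_i)-\nu'(e_i)}.\]
Its norm is thus at most $p^{(d+1)m}$. The uniformizers generate $L^\times$, so $t\coloneqq r_z(u)\notin K_p$ for some uniformizer $u$. The eigenvalues of $t$ have absolute value at most $p^d$, and so $\|t\|_p\le p^{(d+1)m+d}$.
\end{proof}

For large $p$ define
\[\Delta_p\coloneqq\{\gamma\in G(\Q)^+:\ \gamma\in K^p\text{ away from }p,\quad 1<\|\gamma^{-1}\|_p\le p^{c_1}\}.\]
This is a union of double cosets of $\Gamma$. A coset $\Gamma\gamma\subset\Delta_p$ is determined by the lattice $\gamma^{-1}(\Lambda\otimes\Z_p)$, which has index $p^{mc_1}$ in $p^{-c_1}\Lambda\otimes\Z_p$. Hence, for a constant $c_2$,
\begin{equation}\label{eq:count}
\#(\Gamma\backslash\Delta_p)\le p^{c_2}.
\end{equation}

\begin{cor}\label{cor:conjugate}
If $p$ is large and $x=[z]$ is not bounded at $p$, then $[\gamma z]$ is a Galois conjugate of $x$ over $k$ for some $\gamma\in\Delta_p$.
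\end{cor}
\begin{proof}
Take $t$ from Lemma \ref{lem:displacement}. The point $[z,t]$ is conjugate to $x$ over $E_z$, so it lies in $S$. Thus $\gamma t\in K$ for some $\gamma\in G(\Q)^+$. Then $[z,t]=[\gamma z]$ and $\gamma\in\Delta_p$.
\end{proof}

\section{Hasse Invariants}\label{sec:hasse}

Let $\mc S^*$ be the closure of $S^*$ in $\PP^M_{\mc O_k}$, and let $\mc S$ be the complement of the closure of the boundary. A subscript $v$ denotes the fibre at a finite place $v$ of $k$. Let $\mathbb V_p$ be the $p$-adic \'etale local system on $S$ attached to $V$.

The next theorem is due to Esnault--Groechenig and Pila--Shankar--Tsimerman \cite[\S7 and Appendix]{PST21}; see also \cite{BST24}. Its last assertion rests on the comparison theorem of \cite{DLLZ23}.

\begin{thm}\label{thm:crystalline}
Suppose that $G$ has real rank at least $2$ and that $K$ is small enough. Spread out a smooth projective toroidal compactification of $S$ to a pair $(\overline{\mc S},\mc D)$. Let $v$ be a place of $k$ above a large prime $p$. Then $\mathbb V_p$ is crystalline at $v$ in the sense of \cite{Fal89}: over $W(\overline\F_v)$, it is associated with a logarithmic Fontaine--Laffaille module $\mc M_v$ on the completion of $(\overline{\mc S},\mc D)$. The generic fibre of the filtered bundle $\mc M_v$ is the canonical extension of the filtered automorphic bundle attached to $V$.
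\end{thm}

By functoriality, the fibre of $\mathbb V_p$ at a $v$-adic point with reduction in $\mc S_v$ is a crystalline representation. Its Frobenius slopes are those of $\mc M_v$ at the reduction. Since $V$ is self-dual, conventions about signs and duals play no role below.

\begin{prop}\label{prop:hasse}
After enlarging $k$, the following holds for every large prime $p$ which splits completely in $k$ and every place $v\mid p$. There is a hypersurface section of $\mc S^*_v$, defined over $\F_v$ and of degree $O(p)$, with this property. If $[z]$ is special and $\iota\colon\Qb\to\Qb_p$ is an embedding above $v$ under which $\mu_z$ is not defined over $\Q_p$, then the reduction of $\iota([z])$ lies on it.
\end{prop}
\begin{proof}
For large $p$ the fibre $\mc S^*_v$ is geometrically integral, and its boundary lies in a hypersurface section of bounded degree. So we need only consider points which reduce into $\mc S_v$.

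\emph{Suppose that $(G,X)$ is not of abelian type.} Then $G$ is of type $D$, $E_6$ or $E_7$, its real rank is at least $2$, and Theorem \ref{thm:crystalline} applies. The filtration of $\mc M_v$ has jumps $-1,0,1$, and $\Gr^{-1}$ has rank $n$. Modulo $p$, the divided Frobenius $\varphi_{-1}=p\varphi$ kills $\Fil^0$. It therefore induces
\[\mathrm{Fr}^*\Gr^{-1}\longrightarrow\mc M_v/p\longrightarrow\Gr^{-1}.\]
The determinant of this map is a section $\mathrm{Ha}_v$ of $(\det\Gr^{-1})^{1-p}$ on the geometric special fibre of $\overline{\mc S}$. It is nonzero at a point of $\mc S_v$ exactly when all iterates of $\varphi_{-1}$ have rank $n$ modulo $p$ there. Equivalently, the slope $-1$ has multiplicity $n$.

Consider a special point $[z]$ with torus $T$, and an embedding $\iota$. By reciprocity, the local Galois group acts on the fibre of $\mathbb V_p$ through $T(\Q_p)$, and an open subgroup of inertia acts through $r_z$ by local class field theory. Over $\Qb_p$ the representation is a sum of crystalline characters, indexed by the weights $\chi$ of $T$ on $V$. The labelled Hodge--Tate weights of such a character are the numbers $\langle\chi,\tau\mu_z\rangle$ for $\tau\in\Gal(\Qb_p/\Q_p)$. By weak admissibility its slope is their mean.

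It follows that the slope $-1$ has multiplicity $n$ if and only if every weight with $\langle\chi,\mu_z\rangle=-1$ satisfies $\langle\chi,\tau\mu_z\rangle=-1$ for all $\tau$. Each $\tau\mu_z$ takes the value $-1$ on exactly $n$ weights, the value $1$ on their negatives, and $0$ on the others. As $V$ is faithful, the condition says that $\tau\mu_z=\mu_z$ for all $\tau$. So $\mathrm{Ha}_v$ is nonzero at the reduction of $\iota([z])$ if and only if $\mu_z$ is defined over $\Q_p$.

Fix one special point, and enlarge $k$ so that this point and its cocharacter are defined over $k$. For large $p$ which split completely in $k$, it reduces into $\mc S_v$ and shows that $\mathrm{Ha}_v\ne0$.

The pullback of $\mc O(1)$ to $\overline{\mc S}$ is nef on every fibre. The intersection number $\det\Gr^{-1}\cdot\mc O(1)^{n-1}$ can be computed on the generic fibre, so it does not depend on $v$. Hence the closure in $\PP^M$ of the zero locus of $\mathrm{Ha}_v$ on $\mc S_v$ has degree $O(p)$. This locus is stable under $\Gal(\overline\F_v/\F_v)$, because it is described by slopes of fibres of $\mathbb V_p$ and $\mathbb V_p$ is defined over $k$. This gives the required hypersurface section.

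\emph{Suppose that $(G,X)$ is of abelian type.} There is a finite surjection $S_1\to S$ from a component of a Shimura variety of Hodge type, and a moduli map $S_1\to\mc A_g$. Enlarge $k$ so that these maps, one special point of $S_1$, and its cocharacter are defined over $k$. Let $\mc Y$ be the closure of the image of $S_1$ in $\mc S^*\times\mc A_g^*$, where $\mc A_g^*$ is the minimal compactification over $\Z$. For large $p$ the fibre $\mc Y_v$ is geometrically integral, and it is finite over the open set $\mc S_v$.

The classical Hasse invariant pulls back to a section on $\mc Y_v$ of the $(p-1)$st power of the Hodge $\Q$-line bundle. By the Shimura--Taniyama formula, a CM abelian variety has ordinary reduction exactly when its cocharacter is defined over $\Q_p$. The chosen special point shows that the section is nonzero. If $\mu_z$ is not defined over $\Q_p$, then neither is the cocharacter of a lift of $[z]$ to $S_1$, so the section vanishes at its reduction. The same computation of intersection numbers bounds the degree of the image of the zero locus in $\mc S_v$ by $O(p)$.
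\end{proof}

From now on $k$ is fixed as in the proposition.

\section{Auxiliary Polynomials}\label{sec:auxiliary}

We first choose the primes that we will use. For a finite set $P$ of primes, write $s(P)\coloneqq\sum_{p\in P}p^{-1}\log p$.

\begin{lem}\label{lem:primes}
There are a special point $x_0=[z_0]$, a set $\mc P$ of large primes which split completely in $k$, and a number $\alpha>0$ such that:
\begin{enumerate}
\item $s(\mc P\cap[1,Y])=\alpha\log Y+O(1)$ for $Y\ge1$;
\item if $\ell\in\mc P$ and $\gamma\in G(\Q)^+\cap K_\ell$, then $[\gamma z_0]$ is bounded at $\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a prime $q$ which splits completely in $k$ and such that $G_{\Q_q}$ is split. Then $G_{\Q_q}$ has an anisotropic maximal torus with unramified splitting field, namely a Coxeter torus. The group $G_\R$ has a compact maximal torus. By weak approximation for regular elements of $\Lie G$, there is a maximal $\Q$-torus $T_0$ which is conjugate to these tori over $\Q_q$ and $\R$. Every point of $X^+$ factors through a compact maximal torus, and these are all conjugate under $G(\R)^+$. So some $z_0\in X^+$ factors through $T_{0,\R}$.

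The compositum of $k$ and the splitting field of $T_0$ is unramified at $q$. Let $\mc P$ consist of the large primes having the same Frobenius class as $q$ in this field. The Chebotarev density theorem gives (1). For $\ell\in\mc P$ the torus $T_0$ is anisotropic over $\Q_\ell$. As $\ell$ is large, $T_0(\Q_\ell)=T_0(\Z_\ell)\subset K_\ell$. The point $\gamma z_0$ factors through $\gamma T_0\gamma^{-1}$, and (2) follows.
\end{proof}

\begin{prop}\label{prop:auxiliary}
There are constants $c_3,c_4>0$ with the following property. For every $Y\ge1$ and every $P\subset\mc P\cap[1,Y]$, there is a hypersurface section $Z_P\subset S$ of degree $O(Y)$ such that
\[h(x)\ge c_3\,s(P)-c_4\]
for every special point $x\notin Z_P$ which is bounded at all $p\in P$.
\end{prop}
\begin{proof}
Let $R=\bigoplus_dR_d$ be the quotient of $\mc O_k[X_0,\dots,X_M]$ by the ideal of $S^*$. It is flat over $\mc O_k$, and $R/vR$ is a domain when $v$ lies above a large prime. Let $\rho(d)$ be the rank of $R_d$, with $\rho(d)=0$ for $d<0$. For $d,j\ge1$ we have
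\[d^n\ll\rho(d)\ll d^n,\qquad\rho(d)-\rho(d-j)\ll jd^{n-1}.\]
For $v\mid p\in P$, let $H_v\in R$ be a homogeneous lift of an equation of the hypersurface section in Proposition \ref{prop:hasse}. Let $0<\epsilon<1$ be a constant to be chosen, and put
\[d\coloneqq\lceil Y/\epsilon\rceil,\qquad m_p\coloneqq\lfloor\epsilon d/p\rfloor\ge\frac{\epsilon d}{2p},\qquad J_v\coloneqq(v,H_v)^{m_p}\subset R.\]

Filter $R/J_v$ by the powers of $v$. The graded pieces are quotients of the modules $R/(v,H_v^j)$ for $1\le j\le m_p$. Since $H_v$ is not a zero divisor modulo $v$, the length of $(R/J_v)_d$ is at most
\[\sum_{j=1}^{m_p}\big(\rho(d)-\rho(d-j\deg H_v)\big)\ll m_p^2\,p\,d^{n-1}\le\frac{\epsilon^2d^{n+1}}{p}.\]
So the index $I$ of $R_d\cap\bigcap_vJ_v$ in $R_d$ satisfies $\log I\ll\epsilon^2d^{n+1}s(P)$.

Choose $\rho(d)$ monomials which are linearly independent in $R_d$. By the box principle, some nonzero combination $f$ of them lies in every $J_v$ and has coefficients in $\Z$ of absolute value at most
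\[I^{1/\rho(d)}\le\exp\big(C\epsilon^2d\,s(P)\big).\]
Here $C\ge1$ does not depend on $\epsilon$. Let $Z_P$ be the zero locus of $f$.

Let $x$ be as in the statement, and let $w$ be a place of $k(x)$ above $v\mid p\in P$. Scale the coordinates of $x$ to be integral at $w$, with one of them a unit. By Lemma \ref{lem:bounded}(2) and Proposition \ref{prop:hasse}, $H_v(x)$ lies in the maximal ideal at $w$. So $f(x)$ lies in its $m_p$th power. With $|\cdot|_w$ extending $|\cdot|_p$, Lemma \ref{lem:bounded}(1) gives $|f(x)|_w\le p^{-m_p/d_0}$.

At all other places we use the trivial bound. As $f(x)\neq0$, the product formula gives
\[d\,h(x)\ge\sum_{p\in P}\frac{m_p\log p}{d_0}-C\epsilon^2d\,s(P)-\log\rho(d)
\ge d\Big(\frac{\epsilon}{2d_0}-C\epsilon^2\Big)s(P)-\log\rho(d).\]
We take $\epsilon=1/(4Cd_0)$ and divide by $d$.
\end{proof}

\section{Hecke Correspondences}\label{sec:hecke}

In this section $p$ is a large prime and $\gamma\in\Delta_p$. No constant depends on $p$ or $\gamma$. Put
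\[T_\gamma\coloneqq(\Gamma\cap\gamma^{-1}\Gamma\gamma)\backslash X^+,\]
with the two maps $\pi_1,\pi_2\colon T_\gamma\to S$ induced by $z\mapsto z$ and $z\mapsto\gamma z$. They are defined over $\Qb$ and are finite \'etale of the same degree $N=\#(\Gamma\backslash\Gamma\gamma\Gamma)$. They extend to finite maps $T_\gamma^*\to S^*$ of Baily--Borel compactifications, and $\pi_1^*\mc O(1)\cong\pi_2^*\mc O(1)$.

\subsection{The Fibre over a Special Point}

Let $\wt G$ be the simply connected cover of $G$, and let $\wt K\subset\wt G(\A_f)$ be the inverse image of $K$. We use the uniform decay of automorphic matrix coefficients \cite{COU01,Clo03}; see also \cite[\S3]{GMO08}.

\begin{thm}\label{thm:decay}
There is $0<\theta\le1$ with the following property. If $p$ is large, $g\in\wt G(\Q_p)\setminus\wt K_p$, and $\phi\in L^2(\wt G(\Q)\backslash\wt G(\A))$ is $\wt K_p$-invariant of mean zero, then $|\langle g\phi,\phi\rangle|\le p^{-\theta}\|\phi\|^2$.
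\end{thm}

\begin{lem}\label{lem:escape}
Let $Z\subset S$ be a hypersurface section of degree $\delta\le p^{\theta/(2n)}$. Then $\gg N$ of the points $y\in\pi_1^{-1}(x_0)$ satisfy $\pi_2(y)\notin Z$.
\end{lem}
\begin{proof}
All quotients carry their invariant probability measures. We first show that, for real functions $\phi,\psi\in L^2(S)$,
\begin{equation}\label{eq:mixing}
\Big|\int_{T_\gamma}(\phi\circ\pi_1)(\psi\circ\pi_2)-\int_S\phi\int_S\psi\Big|\le2p^{-\theta/2}\|\phi\|\,\|\psi\|.
\end{equation}
We may assume that both have mean zero. The group $\wt K'\coloneqq\gamma^{-1}\wt K\gamma$ agrees with $\wt K$ away from $p$. By strong approximation, the functions $g\mapsto\phi([gz_0])$ and $g\mapsto\psi([\gamma gz_0])$ on $\wt G(\R)$ extend to functions $\phi_1$ and $\psi_2$ on $\wt G(\Q)\backslash\wt G(\A)$, invariant under $\wt K$ and $\wt K'$ respectively. Means and norms are preserved, and the integral over $T_\gamma$ is $\langle\phi_1,\psi_2\rangle$.

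Since $\gamma\notin K_p$, the hyperspecial subgroups $\wt K_p$ and $\wt K'_p$ are distinct. The group $\wt K_p'$ is generated by pro-$p$ subgroups, so its proper open subgroup $\wt K_p'\cap\wt K_p$ has index at least $p$. Let $\Pi$ be the projector onto the $\wt K'_p$-invariant functions. By Theorem \ref{thm:decay},
\[\|\Pi\phi_1\|^2=\int_{\wt K_p'}\langle g\phi_1,\phi_1\rangle\,dg\le(p^{-1}+p^{-\theta})\|\phi\|^2.\]
As $\langle\phi_1,\psi_2\rangle=\langle\Pi\phi_1,\psi_2\rangle$, this proves \eqref{eq:mixing}.

Fix a compact set $\Omega\subset S$ of measure $\omega>0$. Near $\Omega$ the invariant metric and the Fubini--Study metric are comparable, so there $Z$ has $(2n-2)$-dimensional volume $O(\delta)$. By Lelong's inequality, a ball of small radius $\eta$ centred on $Z$ contains $\gg\eta^{2n-2}$ of this volume. A packing argument shows that the points of $\Omega$ within distance $\eta$ of $Z$ have measure $O(\delta\eta^2)$. Take $\eta$ to be a small constant times $\delta^{-1/2}$. The set $\Omega'$ of the remaining points of $\Omega$ then has measure at least $\omega/2$.

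Let $U$ be the ball of radius $\eta$ about $x_0$. Its measure $u$ satisfies $u\gg\delta^{-n}\ge p^{-\theta/2}$. Apply \eqref{eq:mixing} to the indicator functions of $U$ and $\Omega'$. For large $p$, the set $\pi_1^{-1}(U)\cap\pi_2^{-1}(\Omega')$ has measure at least
\[u\omega/2-2p^{-\theta/2}u^{1/2}\ge u\omega/4.\]
Now $\pi_1^{-1}(U)$ consists of $N$ balls of measure $u/N$, centred at the points $y$ above $x_0$. The map $\pi_2$ is a local isometry, so a ball with $\pi_2(y)\in Z$ does not meet $\pi_2^{-1}(\Omega')$. Hence at least $N\omega/4$ of the centres satisfy $\pi_2(y)\notin Z$.
\end{proof}

\begin{cor}\label{cor:fibre}
We have $\displaystyle\sum_{y\in\pi_1^{-1}(x_0)}h(\pi_2(y))\gg N\log p$.
\end{cor}
\begin{proof}
Let $P\coloneqq\mc P\cap[1,p^{\theta/(4n)}]$. Each $\pi_2(y)$ has the form $[\gamma\gamma'z_0]$ with $\gamma'\in\Gamma$. As $p\notin P$, it is bounded at every prime of $P$ by Lemma \ref{lem:primes}. For large $p$, Lemma \ref{lem:escape} applies to $Z_P$. By Proposition \ref{prop:auxiliary}, $\gg N$ terms of the sum are at least $c_3s(P)-c_4\gg\log p$. The other terms are nonnegative.
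\end{proof}

\subsection{Points of Small Height}

\begin{prop}\label{prop:hecke}
There is a constant $c_5>0$ with the following property. For large $p$ and $\gamma\in\Delta_p$, there is a hypersurface section $Z_\gamma\subset S$ of degree $O(N^2)$ which contains $\pi_1(y)$ for every $y\in T_\gamma(\Qb)$ with
\[\max\{h(\pi_1(y)),h(\pi_2(y))\}\le c_5\log p.\]
\end{prop}
\begin{proof}
We map $T_\gamma$ to a hypersurface and estimate the height of its equation in two ways.

\emph{The hypersurface.} Let $\varpi\coloneqq(X_0:\dots:X_n)\colon S^*\to\PP^n$, which is a finite morphism. The height of a point of $\PP^M$ is at most the sum of the heights of those ratios $(X_i:X_j)$ which are defined at it. By Corollary \ref{cor:fibre}, one ratio $g=(X_i:X_j)$ satisfies
\begin{equation}\label{eq:ratio}
\sum_{y\in A}h(g\pi_2(y))\gg N\log p,
\end{equation}
where $A$ is the set of $y\in\pi_1^{-1}(x_0)$ such that $X_i$ and $X_j$ do not both vanish at $\pi_2(y)$.

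The rational map $\Phi\coloneqq(\varpi\pi_1,g\pi_2)$ from $T_\gamma$ to $\PP^n\times\PP^1$ is generically finite, of some degree $e$, onto an irreducible hypersurface. Let $F$ be an irreducible equation of this hypersurface, and let $(a,b)$ be its bidegree. Counting points over a general point of $\PP^n$ gives $eb=N\deg S^*$. On the inverse image in $T_\gamma^*$ of a general line of $\PP^n$, the function $g\pi_2$ has degree $ea$ and the bundle $\pi_2^*\mc O(1)\cong\pi_1^*\mc O(1)$ has degree $N\deg S^*$. Hence
\begin{equation}\label{eq:bidegree}
e(a+b)\le2N\deg S^*.
\end{equation}

\emph{A lower bound for $h(F)$.} For $y\in T_\gamma$, let $\lambda_y$ be a binary linear form vanishing at $g\pi_2(y)$, when this point is defined. For $u$ in a dense open subset of $\PP^n$, the binary form $F(u;\cdot)^e$ is a nonzero multiple of the product of the $\lambda_y$ over the fibre of $\varpi\pi_1$ above $u$. This open set contains a point whose coordinate vector $\zeta$ consists of roots of unity. Let $\xi$ be a fixed coordinate vector of $\varpi(x_0)$, and write
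\[F(\xi+t\zeta;\cdot)=t^r\big(F_1+O(t)\big),\qquad F_1\ne0.\]
Expanding the left side gives $h(F_1)\le h(F)+O(a)$.

The map $\varpi\pi_1$ is open on $T_\gamma$. So, as $t\to0$, every neighbourhood of a point of $A$ eventually meets the fibre above $\xi+t\zeta$. By continuity of roots, $\prod_{y\in A}\lambda_y$ divides $F_1^e$. From (H2) and \eqref{eq:bidegree} we get
\[\sum_{y\in A}h(g\pi_2(y))\le e\,h(F)+O(N).\]
With \eqref{eq:ratio}, this shows that for large $p$,
\begin{equation}\label{eq:lower}
e\,h(F)\gg N\log p.
\end{equation}

\emph{Siegel's lemma.} Put $B\coloneqq c_5\log p$. Let $\Sigma$ be the set of points $y$ as in the statement with $X_i(\pi_2(y))\ne0$. Let $W$ be the space of forms of bidegree $(2a,2b)$ which vanish on $\Phi(\Sigma)$. It contains the multiples of $F$. Hence the dimension $D$ of the space of all forms of this bidegree satisfies
\[D=\binom{2a+n}{n}(2b+1)\le2^{n+1}\binom{a+n}{n}(b+1)\le2^{n+1}\dim W.\]
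The space $W$ is cut out by evaluations at points of $\Phi(\Sigma)$. These are linear forms of height at most $2(a+b)B$. By (H3), $W$ contains a nonzero form $F_2$ with $h(F_2)\ll(a+b)(B+1)$.

If $F$ divided $F_2$, then (H2) and \eqref{eq:bidegree} would give $e\,h(F)\ll N(B+1)$. This contradicts \eqref{eq:lower} when $c_5$ is small and $p$ is large. So $F$ does not divide $F_2$, and
\[\pi_2^*X_i\cdot F_2(\pi_1^*X_0,\dots,\pi_1^*X_n;\ \pi_2^*X_i,\pi_2^*X_j)\]
is a nonzero section of $\pi_1^*\mc O(2a+2b+1)$ on $T_\gamma^*$. It vanishes at every point $y$ in the statement. The pushforward of its divisor under $\pi_1$ has degree $(2a+2b+1)N\deg S^*=O(N^2)$. We take for $Z_\gamma$ a hypersurface section of at most this degree containing it.
\end{proof}

The set which $Z_\gamma$ has to contain depends only on $\Gamma\gamma\Gamma$. We choose one $Z_\gamma$ for each double coset.

\section{Finiteness for Shimura Varieties}\label{sec:proof}

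\begin{proof}[Proof of Theorem \ref{thm:hypersurface}]
Suppose first that $S$ and its embedding are as in Section \ref{subsec:notation}. Put $Y\coloneqq e^{c_6B}$ and $P\coloneqq\mc P\cap(Y,Y^2]$. By Lemma \ref{lem:primes}, $s(P)=\alpha c_6B+O(1)$. We can therefore choose the constant $c_6$ so that, for all $B\ge1$, every prime above $Y$ is large and
\[c_5\log Y\ge B,\qquad c_3\,s(P)-c_4>B.\]

Let $x=[z]$ be special with $h(x)\le B$. If $x$ is bounded at every $p\in P$, then $x\in Z_P$ by Proposition \ref{prop:auxiliary}. Otherwise, Corollary \ref{cor:conjugate} gives $p\in P$ and $\gamma\in\Delta_p$ with $h([\gamma z])=h(x)\le c_5\log p$. Proposition \ref{prop:hecke}, applied to the class of $z$ in $T_\gamma$, gives $x\in Z_\gamma$. Thus all special points of height at most $B$ lie in
\[Z_P\ \cup\ \bigcup_{p\in P}\ \bigcup_{\gamma\in\Gamma\backslash\Delta_p/\Gamma}Z_\gamma.\]
For fixed $p$, the degrees $N$ of the correspondences add up to at most $p^{c_2}$ by \eqref{eq:count}. So the union is a hypersurface section of degree
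\[\ll Y^2+\sum_{p\le Y^2}p^{2c_2}\ll Y^{4c_2+2}.\]
This is at most $e^{cB}$ for a suitable $c$.

Now let $S$ be arbitrary. After shrinking the level and projecting to a simple factor of the adjoint group, we obtain a finite surjection $S'\to S$ and a surjection $S'\to S''$ over $\Qb$, with $S''$ as in Section \ref{subsec:notation}. A special point of $S$ of height at most $B$ lifts to a special point of $S'$. Its image in $S''$ is special and has height $O(B)$ by (H1), so it lies in a hypersurface section of degree $e^{O(B)}$. We pull this divisor back to $S'$ and push it forward to $S$. The two morphisms are fixed, so this multiplies the degree by at most a constant.
\end{proof}

The last step uses the Andr\'e--Oort conjecture, in the following form.

\begin{thm}[{\cite[Thm.~1.1]{PST21}}]\label{thm:AO}
Every irreducible component of the Zariski closure of a set of special points in a Shimura variety is a special subvariety.
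\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Suppose that there are infinitely many special points of height at most $B$. Their Zariski closure has a component $Z$ of positive dimension, in which they are dense. By Theorem \ref{thm:AO}, $Z$ is special. It is therefore the image of a component $S'$ of a Shimura variety under a finite morphism over $\Qb$, induced by an inclusion of Shimura data and a Hecke translation. The inverse images of our points are special and Zariski dense in $S'$. They have bounded height by (H1). This contradicts Theorem \ref{thm:hypersurface} for $S'$.
\end{proof}

\begin{thebibliography}{DLLZ23}

\bibitem[Aut03]{Aut03} P.~Autissier, \emph{Hauteur des correspondances de Hecke}, Bull. Soc. Math. France 131 (2003).

\bibitem[BG06]{BG06} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem[BST24]{BST24} B.~Bakker, A.~N.~Shankar and J.~Tsimerman, \emph{Integral canonical models of exceptional Shimura varieties}, arXiv:2405.12392.

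\bibitem[BSY23]{BSY23} G.~Binyamini, H.~Schmidt and A.~Yafaev, \emph{Lower bounds for Galois orbits of special points on Shimura varieties: a point-counting approach}, Math. Ann. 385 (2023).

\bibitem[BZ01]{BZ01} E.~Bombieri and U.~Zannier, \emph{A note on heights in certain infinite extensions of $\Q$}, Rend. Lincei Mat. Appl. 12 (2001).

\bibitem[Clo03]{Clo03} L.~Clozel, \emph{D\'emonstration de la conjecture $\tau$}, Invent. Math. 151 (2003).

\bibitem[Coh84]{Coh84} P.~Cohen, \emph{On the coefficients of the transformation polynomials for the elliptic modular function}, Math. Proc. Cambridge Philos. Soc. 95 (1984).

\bibitem[Col98]{Col98} P.~Colmez, \emph{Sur la hauteur de Faltings des vari\'et\'es ab\'eliennes \`a multiplication complexe}, Compositio Math. 111 (1998).

\bibitem[COU01]{COU01} L.~Clozel, H.~Oh and E.~Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001).

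\bibitem[Del79]{Del79} P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, Part 2 (1979).

\bibitem[DLLZ23]{DLLZ23} H.~Diao, K.-W.~Lan, R.~Liu and X.~Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).

\bibitem[DP99]{DP99} S.~David and P.~Philippon, \emph{Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des tores}, Ann. Scuola Norm. Sup. Pisa 28 (1999).

\bibitem[EY03]{EY03} B.~Edixhoven and A.~Yafaev, \emph{Subvarieties of Shimura varieties}, Ann. of Math. 157 (2003).

\bibitem[Fal89]{Fal89} G.~Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins University Press, 1989.

\bibitem[GMO08]{GMO08} A.~Gorodnik, F.~Maucourant and H.~Oh, \emph{Manin's and Peyre's conjectures on rational points and adelic mixing}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

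\bibitem[Hab15]{Hab15} P.~Habegger, \emph{Singular moduli that are algebraic units}, Algebra Number Theory 9 (2015).

\bibitem[HP17]{HP17} P.~Habegger and F.~Pazuki, \emph{Bad reduction of genus 2 curves with CM Jacobian varieties}, Compositio Math. 153 (2017).

\bibitem[Mil05]{Mil05} J.~S.~Milne, \emph{Introduction to Shimura varieties}, Clay Math. Proc. 4 (2005).

\bibitem[Moc17]{Moc17} L.~Mocz, \emph{A new Northcott property for Faltings height}, arXiv:1709.06098.

\bibitem[PST21]{PST21} J.~Pila, A.~N.~Shankar and J.~Tsimerman, \emph{Canonical heights on Shimura varieties and the Andr\'e--Oort conjecture}, with an appendix by H.~Esnault and M.~Groechenig, arXiv:2109.08788.

\bibitem[Sal23]{Sal23} P.~Salberger, \emph{Counting rational points on projective varieties}, Proc. Lond. Math. Soc. 126 (2023).

\bibitem[Tsi18]{Tsi18} J.~Tsimerman, \emph{The Andr\'e--Oort conjecture for $\mc A_g$}, Ann. of Math. 187 (2018).

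\bibitem[Zha95]{Zha95} S.-W.~Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995).

\end{thebibliography}

\end{document}
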